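\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\hr}{\hat\rho}
\newcommand{\nn}{\mathbf n}
\newcommand{\jj}{\mathbf j}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Two-dimensional Riemann problems for potential flow]
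{Vanishing Viscosity Approach to Two-Dimensional Riemann Problems and Shock Reflection for Potential Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study self-similar solutions of the Euler equations for two-dimensional potential flow of a polytropic gas with $1<\gamma<2$. For all bounded irrotational initial data that depend only on the polar angle, we construct a global self-similar entropy solution, in the plane or in a sector of any opening with impermeable walls. There is no restriction on the size of the data or on the wave pattern. In particular, the problem of shock reflection by a wedge has a global entropy solution for every wedge angle and every shock strength, including the regime in which regular reflection is impossible. The solutions are strong limits of a viscous eikonal equation coupled to a viscous continuity equation. The dissipation estimate and the entropy condition come from the Gauss--Bonnet theorem for the level curves of the potential. Convergence follows from a compensated compactness argument that allows change of type, stagnation and vacuum.
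\end{abstract}

\maketitle

\section{Introduction}

This paper deals with global entropy solutions of the Euler equations for potential flow in two space dimensions,
\begin{equation}\label{euler}
\rho_t+\dv(\rho\nabla\Phi)=0,\qquad
\Phi_t+\tfrac12|\nabla\Phi|^2+\tfrac12\rho^{\gamma-1}=0 .
\end{equation}
Here $\rho\ge0$ is the density and $\nabla\Phi$ is the velocity. The constants have been fixed by scaling $\rho$ and adding a multiple of $t$ to $\Phi$. We assume throughout that
\[
1<\gamma<2,
\]
which covers air and monatomic gases. In polar coordinates $(r,\alpha)$, the general Riemann problem is
\begin{equation}\label{data}
(\rho,\Phi)|_{t=0}=\big(\rho_0(\alpha),\,rf(\alpha)\big),
\qquad 0\le\rho_0\in L^\infty,\quad f\ \text{Lipschitz}.
\end{equation}
It is posed in the plane, or in a sector with no mass flux through the walls. It contains von Neumann's shock reflection problem, Lighthill's diffraction problem, and Prandtl's problem of a stream that meets a ramp. The problem is invariant under dilations, so one looks for $\rho=\rho(\xi)$ and $\Phi=t(\varphi(\xi)+\frac12|\xi|^2)$, where $\xi=x/t$. This gives
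\begin{equation}\label{self}
\dv(\rho\nabla\varphi)+2\rho=0,\qquad
\rho^{\gamma-1}+|\nabla\varphi|^2+2\varphi=0 .
\end{equation}
Equation \eqref{self} is of mixed elliptic-hyperbolic type, and the place where the type changes is unknown.

The existence results for \eqref{self} that we know of construct a wave pattern chosen in advance. Chen--Feldman \cite{CF10,CF18} obtained regular reflection for all wedge angles down to the detachment angle. Elling--Liu \cite{EL} and Bae--Chen--Feldman \cite{BCF} obtained attached shocks on a ramp. Certain interactions of four shocks are treated in \cite{CCHLW}, and of four rarefaction waves in \cite{LZ}; see \cite{Serre09} for the Chaplygin gas. Beyond detachment one expects Mach reflection, which Morawetz \cite{Mor94} studied by asymptotic methods. Computations for weak shocks show a sequence of supersonic patches and triple points \cite{TH}, so it is not clear what pattern one should try to construct. To our knowledge, global existence has been open in this regime, and for general data \eqref{data}.

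For other flows that depend on two variables, vanishing viscosity and compensated compactness give solutions with no knowledge of their structure. This was done for spherically symmetric flow by Chen--Perepelitsa \cite{CP}, and for transonic nozzle flow and spherically symmetric flow with every $\gamma>1$ by Chen--Schrecker \cite{CS}, whose paper is our starting point. Those systems are hyperbolic. For steady potential flow, which is of mixed type, Morawetz \cite{Mor85,Mor95} proved compactness assuming that stagnation and vacuum are absent and that the flow angle is bounded. Chen--Slemrod--Wang \cite{CSW} found viscous approximations that stay away from vacuum, and Chen--Giron--Schulz \cite{CGS} treated supersonic flow with vacuum for $\gamma=3$; see the survey \cite{Chen}. These frameworks do not apply to \eqref{self}. Far away, $\nabla\varphi$ points nearly in the direction of $-\xi$. In the plane it therefore has degree one, so stagnation must be allowed and the flow angle is multivalued.

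We prove that problem \eqref{euler}--\eqref{data} always has a global self-similar entropy solution. The substitution $\varphi=-a^2/2$ turns \eqref{self} into the steady system with a source term. The argument then has three parts.

First, we regularize Bernoulli's law by a viscous eikonal equation and the continuity equation by a diffusion. A similar coupling appears in the regularized Hughes model of pedestrian flow \cite{DMPW}. The approximate flow is exactly irrotational, and $a$ has no local maximum. The Gauss--Bonnet theorem then takes the place of the flow angle in the entropy identity of \cite{OHW,Mor85}. It bounds the dissipation, and also the size of a system of cuts outside which the angle is single-valued. The cuts play the role of the minimal connections of \cite{BCL}.

Second, we reduce the Young measure with no bound on the angle and no distance from stagnation or vacuum. We use exponential entropies, as do DiPerna \cite{DiPerna}, Serre \cite{Serre86} and Morawetz \cite{Mor95}, together with an identity that has the same sign in the elliptic and hyperbolic regions.

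Third, we recover the initial data. As in \cite{CS}, the viscous problems are solved in expanding bounded domains, and boundary layers are allowed. We show that the entropy inequality prevents any loss of density in each direction, while the total mass cannot increase. This is where $\gamma<2$ is needed.

The result concerns existence only. We do not prove uniqueness, describe the wave pattern, or exclude vacuum. The data are attained strongly in $L^1_{loc}$, but we do not show that the solution coincides with the incoming planar waves outside a bounded set of $\xi$.

In \S2 we define entropy solutions and state the main theorems. The approximate solutions are constructed in \S3 and estimated in \S4. Compactness is proved in \S5. In \S6 we pass to the limit, and in \S7 we treat sectors and shock reflection.

\section{Entropy Solutions and Main Theorems}

We write $v^\perp=(-v_2,v_1)$ and $v\times v'=v^\perp\cdot v'$. The outer unit normal is $\nn$, and $\angle(v,v')\in[0,\pi]$ is the angle between two vectors. Boundary integrals are taken with respect to arc length.

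\subsection{Entropy}
Let $N=\frac2{\gamma-1}>2$. Where $\varphi<0$, set
\[
a=\sqrt{-2\varphi},\qquad u=-\nabla a,\qquad q=|u|,\qquad y=1-q^2,\qquad \hr=y^{N/2}.
\]
Then \eqref{self} says that $q\le1$, $\rho=a^N\hr$, and
\begin{equation}\label{red}
\dv(\hr u)=S:=\frac{\hr\,\big((N+1)q^2-2\big)}{a},\qquad \dv u^\perp=0 .
\end{equation}
Write $u=qe$ with $e=(\cos\theta,\sin\theta)$, and put $\zeta=\log q$. The state space is
\[
\cS=\{(\zeta,\theta):\ \zeta\le0,\ \theta\in\R\}.
\]
Vacuum corresponds to $\zeta=0$ and stagnation to $\zeta=-\infty$. The Mach number is given by $M^2=Nq^2/y$. It equals $1$ at $q_*=(N+1)^{-1/2}$, and we put $\zeta_*=\log q_*$. Let $m=\sqrt{1+M^2}$ and $g=m\hr$. With primes denoting $d/d\zeta$,
\begin{equation}\label{calc}
\hr'=-M^2\hr,\qquad (M^2)'=2M^2+(\gamma-1)M^4,\qquad (g^2)'=(\gamma-3)M^4\hr^2 .
\end{equation}
Thus $g$ decreases from $1$ to $0$. Note that $m$ is integrable near $\zeta=0$.

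Let $\tau=\int_{\zeta_*}^\zeta\hr^{-1}d\zeta$, and fix $0<h<\min\{\frac14,\frac N2-1\}$. Then
\begin{equation}\label{tau}
\tau\hr=\frac{y}{N-2}+O(y^{1+h})\quad(q\ge q_*),\qquad \tau=\zeta+O(1)\quad(q\le q_*).
\end{equation}
Hence $\tau\hr u$ is continuous on $\{|u|\le1\}$, and $|\tau\hr u|\le Cy$. Moreover, $a\tau S$ is bounded below, is nonnegative for $q\le q_*$, and tends to $+\infty$ as $q\to0$. We give it the value $+\infty$ at $q=0$.

An \emph{entropy} is a continuous map $Q$ from $\cS$ to $\R^2$ or $\mathbb C^2$, smooth for $\zeta<0$, such that
\[
dQ=A\,d(\hr u)+B\,d(u^\perp)
\]
for some scalar multipliers $A$ and $B$. The form on the right is closed if and only if
\begin{equation}\label{AB}
A_\zeta=B_\theta/\hr,\qquad B_\zeta=(M^2-1)\hr A_\theta .
\end{equation}
We measure the size of $Q$ at a point of $\cS$ by
\[
\langle Q\rangle=|Q|/q+g|A|+|B|+g|A_\theta|+|B_\theta| .
\]
The multipliers $(\tau,\theta)$ give the classical entropy $Q_*=\theta u^\perp+(\tau\hr-1)u$; see \cite{OHW,Mor85,CSW}. The natural admissibility condition is $\dv Q_*\ge\tau S$, but it involves the multivalued angle. For smooth flows, $-\dv(\theta u^\perp)$ is $q$ times the curvature of the level curves of $a$. Its integral can therefore be estimated by the Gauss--Bonnet theorem, which leads to \eqref{entropy} below.

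\subsection{Entropy Solutions}
To treat the plane and sectors together, we work on the flat cone $\cC$ with metric $dr^2+r^2d\alpha^2$, where $\alpha\in\R/\Theta\mathbb Z$. Its tip is $O$. The plane is the case $\Theta=2\pi$.

\begin{definition}\label{def}
A pair $(\rho,\varphi)$, with $0\le\rho\in L^\infty_{loc}(\cC)$ and $\varphi$ locally Lipschitz, is a \emph{self-similar entropy solution} of \eqref{euler}--\eqref{data} if the following hold.
\begin{enumerate}
\item[(i)] $\rho^{\gamma-1}+|\nabla\varphi|^2+2\varphi=0$ a.e., and for every compactly supported Lipschitz function $\psi$ on $\cC$,
\[
\int(\rho\nabla\varphi\cdot\nabla\psi-2\rho\psi)\,d\xi=0 .
\]
\item[(ii)] For almost every translate $K\subset\{\varphi<0\}\setminus\{O\}$ of any closed rectangle, with vertices $v_1,\dots,v_4$,
\begin{equation}\label{entropy}
\int_K\tau S\,d\xi\le\int_{\partial K}\Big((\tau\hr-1)u\cdot\nn+\angle(\nn,-u)\,|u\times\nn|\Big)
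-\frac\pi2\sum_{l=1}^4\big(a(v_l)-\min_Ka\big).
\end{equation}
\item[(iii)] As $t\to0+$, $(\rho,\nabla\Phi)(t,\cdot)\to(\rho_0,\nabla(rf))$ in $L^1_{loc}(\cC)$.
\end{enumerate}
\end{definition}

Condition (ii) implies the entropy condition that is customary for potential flow \cite{CF18}.

\begin{proposition}\label{shock}
Let $(\rho,\varphi)$ satisfy {\rm(i)} and {\rm(ii)}. Suppose that the blow-ups of $\nabla\varphi$ at a point of $\{\varphi<0\}\setminus\{O\}$ converge in $L^1_{loc}$ to two distinct constant states separated by a line, with nonzero mass flux across the line. Then the density increases across the line in the direction of $\nabla\varphi$.
\end{proposition}

\subsection{Main Theorems}

\begin{theorem}[Riemann Problems]\label{main}
Let $1<\gamma<2$ and $\Theta>0$. For all data \eqref{data} on $\cC$, and in particular on $\R^2$, there is a global self-similar entropy solution. It satisfies
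\[
\big|\sqrt{-2\varphi}-|\xi|\big|\le C,
\]
where $C$ depends only on $\gamma$, $\Theta$, $\|\rho_0\|_{L^\infty}$ and $\|f\|_{W^{1,\infty}}$. If the data are even in $\alpha$, the solution can be taken even.
\end{theorem}

\begin{theorem}[Shock Reflection and Flows in Sectors]\label{wedge}
Let $1<\gamma<2$, and let $\Lambda$ be a sector of any opening in $(0,2\pi]$. For all data \eqref{data} in $\Lambda$, there is a global self-similar entropy solution with $\rho\nabla\varphi\cdot\nn=0$ on the walls. This means that Definition {\rm\ref{def}} holds in $\Lambda$, with test functions that need not vanish on $\partial\Lambda$.

In particular, the reflection problem for a planar shock of any strength that meets a symmetric wedge of any half-angle $\theta_w\in(0,\frac\pi2)$ has a global self-similar entropy solution.
\end{theorem}

\section{Viscosity Approximate Solutions}

There are two parameters: a large radius $R$ and a viscosity $0<\eps\le\eps_0(R)$. Constants $C$ and $c$ are independent of both, while $C_R$ may depend on $R$.

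Choose smooth functions $f_R$ and $\rho_R>0$, bounded in $W^{1,\infty}$ and $L^\infty$ respectively, with $f_R\to f$ in $H^1$ and $\rho_R\to\rho_0$ in $L^1$ as $R\to\infty$. Take them even if the data are even. Set
\[
\bar a=r-f_R(\alpha),\qquad \Omega_R=\{\bar a<R\}.
\]
Define $q_\partial(\alpha)$ by $R^N\hr(q_\partial)=\rho_R$, and let $J=\hr(q_\partial)q_\partial$. We round the tip by a fixed smooth rotationally symmetric cap, scaled to lie in $\{r\le\eps\}$. The cap has total curvature $2\pi-\Theta$, and its total absolute curvature does not depend on $\eps$. Thus $\Omega_R$ is a smooth disc.

The diffused quantity is
\[
\sigma=\hr+\int_\zeta^0\hr\,d\zeta,\qquad \sigma'=-m^2\hr .
\]
The map $q\mapsto\sigma$ is a decreasing bijection from $(0,1]$ to $[0,\infty)$, and $\hr\le\sigma$. In the viscous problem, $q,\zeta,\hr,\tau$ are functions of the unknown $\sigma$. We keep $u=-\nabla a$, but its length $p=|u|$ is now different from $q$. In the definition of $S$, we replace the denominator $a$ by $\max\{a,1/R\}$.

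Fix a smooth function $0\le b\le1$ with $b(q)=0$ for $q\le q_*/2$ and $b(q)=1$ for $q\ge q_*$. The approximate problem is
\begin{equation}\label{visc}
\begin{cases}
\eps\Delta a+|\nabla a|^2=q^2&\text{in }\Omega_R,\\
\dv\jj=S-\eps\sigma,\qquad \jj:=\hr u-\eps\nabla\sigma,&\text{in }\Omega_R,\\
a=R,\qquad \jj\cdot\nn=-Jb(q)&\text{on }\partial\Omega_R .
\end{cases}
\end{equation}
The first equation can be written as $\eps\dv u=p^2-q^2$.

\begin{proposition}\label{exist}
Problem \eqref{visc} has a smooth solution with
\[
c\eps\le q<1\ \text{ and }\ p\le C\ \text{ on }\overline{\Omega_R},\qquad
u=-p\,\nn\ne0\ \text{ on }\partial\Omega_R .
\]
It can be taken even if the data are even.
\end{proposition}

\begin{proof}
1. Put $q=1$ and $\hr=0$ for $\sigma\le0$. Given $\sigma\in C(\overline{\Omega_R})$, solve
\[
\eps^2\Delta\Psi=q^2\Psi,\qquad \Psi|_{\partial\Omega_R}=1 .
\]
Then $0<\Psi\le1$, and $\partial_{\nn}\Psi>0$ by Hopf's lemma. At scale $\eps$, the geometry and the coefficient are uniformly bounded. Elliptic estimates \cite{GT} give $\eps|\nabla\Psi|\le C$, so $\Psi\ge\frac12$ within distance $c\eps$ of the boundary. Elsewhere, Harnack's inequality and the interior estimate give $\eps|\nabla\Psi|\le C\Psi$. Hence $a=R+\eps\log\Psi$ solves the first equation, and $p\le C$.

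2. With $u,\hr,S,b$ so determined, let $\tilde\sigma$ solve
\[
\eps\int(\nabla\tilde\sigma\cdot\nabla\psi+\tilde\sigma\psi)
=\int(\hr u\cdot\nabla\psi+S\psi)+\int_{\partial\Omega_R}Jb\,\psi
\qquad(\psi\in H^1).
\]
The data are bounded independently of $\sigma$, so $\tilde\sigma$ lies in a fixed bounded subset of a H\"older space. The map $\sigma\mapsto\tilde\sigma$ is continuous and preserves evenness. Schauder's theorem gives a fixed point, which is $C^1$ up to the boundary by elliptic regularity.

3. Testing with $\min\{\sigma,0\}$ gives $\sigma\ge0$. At a boundary zero of $\sigma$ we would have $\eps\partial_{\nn}\sigma=J>0$, which is impossible. Since $\hr\le\sigma$, the second equation is a linear homogeneous equation for $\sigma$ with bounded coefficients. Harnack's inequality gives $\sigma>0$ everywhere, and the solution is therefore smooth.

4. Suppose that $q<q_*/2$ at a maximum point of $\sigma$. This point is not on the boundary, where we would have $\eps\partial_{\nn}\sigma=-\hr p<0$. At an interior maximum,
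\[
-q^2/\eps\le\hr\dv u\le\dv\jj\le-\eps\sigma ,
\]
because $S<0$ there. Thus $q\ge c\eps$.
\end{proof}

By an arbitrarily $C^\infty$-small perturbation supported in $\Omega_R$, we make $a$ a Morse function, and we redefine $q$ by the first equation of \eqref{visc}. This adds an arbitrarily small smooth function to the second equation. We choose it so small that it affects none of the estimates or limits below, and omit it from the notation.

\section{Uniform Estimates}

In this section $(a,\sigma)$ is the viscous solution. Away from the critical points of $a$, set
\[
e=u/p,\qquad \lambda=\log(p/q),\qquad \varkappa=-\dv e .
\]
Thus $\varkappa$ is the geodesic curvature of the boundary of a sublevel set of $a$. The dissipation is
\begin{equation}\label{D}
D=\eps m^2|\nabla\zeta|^2+\frac{\lambda(p^2-q^2)}{\eps}
\ \ge\ \eps m^2|\nabla\zeta|^2+\frac{2(p-q)^2}{\eps}.
\end{equation}

At a critical point, $\Delta a>0$. Hence $a$ has no interior local maximum. Consequently, \emph{if $K\subset\overline{\Omega_R}$ is a topological disc, every component of $K\cap\{a<t\}$ is simply connected}, since a hole would contain a local maximum. Let $n(t)$ be the number of components of $\{a<t\}$, and fix a global minimum point $P_0$.

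\begin{lemma}\label{cuts}
There are broken gradient lines $\Gamma_l$, each descending from a saddle to a local minimum, such that every critical point other than $P_0$ is an endpoint of exactly one of them. For every regular value $t\in(\min a,R)$, exactly $n(t)-1$ of them cross the level $t$.
\end{lemma}

\begin{proof}
From each saddle, follow the two descending gradient lines. If one of them reaches another saddle, continue it downward until it reaches a minimum. This defines a graph whose vertices are the minima and whose edges are the saddles. There are no maxima, so by Morse theory the graph is homotopy equivalent to the disc $\Omega_R$. It is therefore a tree. Root it at $P_0$, and for each saddle keep the branch that leads away from the root.

The number of these branches that cross the level $t$ is the number of minima other than $P_0$ below $t$, minus the number of saddles below $t$. This is the Euler characteristic of $\{a<t\}$ minus one, which is $n(t)-1$.
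\end{proof}

We include the cuts in the dissipation measure:
\[
\cD^\eps=D\,d\xi+\sum_lp\,\mathcal H^1|_{\Gamma_l}.
\]
Let $\Theta_\eps(t)$ be $2\pi$ minus the total Gaussian curvature of $\{a<t\}$. Set
\[
F=\tau\jj+(\lambda-1)u,\qquad F_\partial=q_\partial-\tau(q_\partial)J .
\]

\begin{proposition}\label{energy}
We have
\begin{gather}
\dv F=D+p\varkappa+\tau(S-\eps\sigma),\label{ident}\\
|F-(\tau\hr-1)qe|\le C|\log\eps|\sqrt{\eps D},\label{Ferr}
\end{gather}
and $F\cdot\nn\le F_\partial$ on $\partial\Omega_R$. For every Lipschitz function $w\ge0$,
\begin{multline}\label{weighted}
\int w(a)\,d\cD^\eps+\int\big(w(a)\tau S-w'(a)F\cdot u\big)d\xi+\int_{\min a}^Rw\,\Theta_\eps\,dt\\
\le w(R)\int_{\partial\Omega_R}F_\partial+C\eps\int w(a)\,d\xi .
\end{multline}
In particular, $\cD^\eps(\Omega_R)+\int|\tau S|\le C_R$.
\end{proposition}

\begin{proof}
Using $\dv u=u\cdot\nabla\log p-p\varkappa$, we compute
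\begin{align*}
\dv(\tau\jj)&=\tau(S-\eps\sigma)+u\cdot\nabla\zeta+\eps m^2|\nabla\zeta|^2,\\
\dv((\lambda-1)u)&=\lambda\dv u+p\varkappa-u\cdot\nabla\zeta .
\end{align*}
Their sum is \eqref{ident}. The critical points are nondegenerate, so $F\in W^{1,1}$ and the identity holds across them. Estimate \eqref{Ferr} follows from \eqref{D} and the bounds
\[
g|\tau|\le C|\log\eps|,\qquad p|\lambda|\le(1+\lambda_+)|p-q|,\qquad \lambda\le C|\log\eps| .
\]

On the boundary,
\[
F\cdot\nn=(1-\lambda)p-\tau Jb\le q-\tau Jb .
\]
For $q\ge q_*$, the right side has $q$-derivative $1-J/(\hr q)$, and $\hr q$ is decreasing. Its maximum on this range is thus attained at $q_\partial$. For $q\le q_*$ it is at most $q_*+CJ$. This is less than $F_\partial$ for large $R$, since $J\to0$ and $F_\partial\to1$.

By the coarea formula and the Gauss--Bonnet theorem,
\[
\int w(a)p\varkappa\,d\xi=\int_{\min a}^Rw(t)\big(\Theta_\eps(t)+2\pi(n(t)-1)\big)dt .
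\]
Multiply \eqref{ident} by $w(a)$ and integrate. Lemma \ref{cuts} and the upper bound $\tau\sigma\le C$ give \eqref{weighted}. For the last assertion, take $w=1$ and use $\tau S\ge-C_R$.
\end{proof}

For the rest of this section, $\cB'\Subset\cB$ are concentric Euclidean discs in the flat part of $\Omega_R$. The gradient of the angle $\theta$ of $e$ is defined away from the critical points. Put
\[
D_1=D+\eps\mathbf 1_{\{|\lambda|<1\}}\big(|\nabla\lambda|^2+|\nabla\theta|^2\big).
\]

\begin{lemma}\label{angle}
For $\psi\in C_c^1(\cB)$,
\[
\int\psi^2D_1\le C\int\psi^2D+C\eps|\log\eps|^2\int|\nabla\psi|^2 .
\]
\end{lemma}

\begin{proof}
Since $u$ is irrotational,
\[
|\nabla\log p|^2+|\nabla\theta|^2=(\dv u/p)^2-2(\nabla\lambda+\nabla\zeta)\times\nabla\theta .
\]
Let $k$ be smooth and nondecreasing, with $k=0$ on $(-\infty,-2]$ and $k=1$ on $[-1,\infty)$. Multiply the identity by $\eps\psi^2k(\lambda)^2$ and integrate. Where $\lambda\ge-2$, we have $\eps(\dv u/p)^2\le CD$. The term containing $\nabla\zeta$ is handled by Young's inequality. For the remaining term, let $k_1(\lambda)=\int_{-2}^\lambda k^2$. Then
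\[
\int\psi^2k^2\,\nabla\lambda\times\nabla\theta=-\int k_1\nabla\psi^2\times\nabla\theta,
\qquad 0\le k_1\le C|\log\eps|\,k .
\]
Another application of Young's inequality completes the proof.
\end{proof}

\begin{lemma}\label{lift}
On $\cB'$ there are a Lipschitz function $0\le\chi\le1$ and a real function $\theta$, smooth on $\{\chi<1\}$, such that $e=(\cos\theta,\sin\theta)$ a.e.\ and
\[
\int_{\cB'}\Big(\eps|\nabla\chi|^2+\frac{q^2}{\eps}\mathbf 1_{\{\chi>0\}}\Big)
\le C(\cB,\cB')\big(1+\cD^\eps(\cB)\big).
\]
\end{lemma}

\begin{proof}
1. Let $\Gamma=\bigcup\Gamma_l$. If $P_0\in\cB$, also draw a segment from $P_0$ to $\partial\cB$. A loop in $\cB'$ that avoids these curves winds equally about the two endpoints of each $\Gamma_l$, and does not wind about $P_0$. The two endpoints have opposite indices, so $e$ has degree zero along the loop. Hence $e$ has a smooth angle $\theta$ off the curves. It remains to construct $\chi$ equal to $1$ on them. For the segment, a cutoff of width $\eps$ suffices.

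2. We claim that there is $c_0>0$ with the following property. If a disc $\cB_d\subset\cB$ of radius $d$ is centered on $\Gamma$ and $\cD^\eps(\cB_d)\le c_0\eps$, then
\begin{equation}\label{small}
d\exp(\bar\zeta)\le\eps,
\end{equation}
where $\bar\zeta$ is the mean of $\zeta$ on $\cB_d$.

If \eqref{small} fails, then equality holds for a smaller concentric disc. Rescale that disc to the unit disc, replacing $a$ by $(a-a(\text{center}))/\eps$ and $q$ by $dq/\eps$. Then $\Delta\exp(a)=q^2\exp(a)$, the mean of $\log q$ is zero, and
\[
\int|\nabla\log q|^2+\int(p-q)^2+\int_\Gamma p\le c_0 .
\]
Suppose this happens for a sequence $c_0\to0$. By Trudinger's inequality, $q\to1$ in every $L^s$ with $s<\infty$. By Harnack's inequality and the $W^{2,s}$ estimates, $a$ is precompact in $C^1_{loc}$. Hence $p\to1$ locally uniformly. The cut through the center then has no endpoint in the disc of radius $\frac12$, so $\int_\Gamma p\ge\frac14$ eventually. This contradiction proves the claim.

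3. Let $\cB_d$ be a disc as in the claim, with $\cB_{2d}\subset\cB$. Extend $\zeta|_{\cB_d}$ by inversion to a function $\zeta^\sharp$ on $\cB_{2d}$. By \eqref{small} and Trudinger's inequality,
\[
\int_{\cB_{2d}}|\nabla\zeta^\sharp|^2\le C,\qquad \int_{\cB_{2d}}\exp(2\zeta^\sharp)\le C\eps^2 .
\]
Take a cutoff $\psi$ supported in $\cB_{2d}$, with $\psi=1$ on $\cB_d$ and $|\nabla\psi|\le C/d$. The function
\[
\psi\,\big(1-(\zeta-\zeta^\sharp)_+\big)_+
\]
equals $1$ on $\overline{\cB_d}$. Where it is positive, $q\le3\exp(\zeta^\sharp)$. Its gradient is at most $|\nabla\psi|+|\nabla\zeta^\sharp|+|\nabla\zeta|$.

4. Let $d_0=\frac12\operatorname{dist}(\cB',\partial\cB)$. At each point of $\Gamma\cap\overline{\cB'}$, take the largest $d\le d_0$ for which the open disc satisfies $\cD^\eps(\cB_d)\le c_0\eps$. If $d<d_0$, the closed disc has measure at least $c_0\eps$. By Besicovitch's theorem, at most $C+C\cD^\eps(\cB)/\eps$ of the closed discs cover $\Gamma\cap\overline{\cB'}$. Let $\chi$ be the maximum of the corresponding functions from Step 3 and of the cutoff for the segment. In the required integral, each disc contributes $C\eps$, and $\eps\int|\nabla\zeta|^2$ is counted only once.
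\end{proof}

\begin{proposition}\label{production}
Suppose that $\cD^\eps(\cB)$ and $\sup_\cB|S|/\hr$ are bounded along a sequence $\eps\to0$, in which $R$ may vary. Then there are functions $\cE^\eps\ge1$, bounded in $L^1(\cB')$, such that every entropy with $\langle Q\rangle$ bounded satisfies
\begin{equation}\label{prod}
\dv Q(\zeta,\theta)=\mu+\dv E,\qquad
|\mu|\le\langle Q\rangle\cE^\eps,\qquad |E|\le\langle Q\rangle\sqrt{\eps\cE^\eps}
\end{equation}
in $\cB'$. If $Q$ is $2\pi$-periodic in $\theta$, one can take $|\mu|\le|AS|+C_Q(D_1+\eps|\log\eps|)$.
\end{proposition}

\begin{proof}
Put $E_1=\eps\nabla\sigma+\hr(qe-u)$ and $E_2=(qe-u)^\perp$. Then
\[
\dv(\hr qe)=S-\eps\sigma+\dv E_1,\qquad \dv(qe^\perp)=\dv E_2,\qquad
|E_1|/g+|E_2|\le C\sqrt{\eps D}.
\]
Let $V=Q-AE_1-BE_2$. Where $\theta$ is smooth, the chain rule gives
\[
\dv V=A(S-\eps\sigma)-E_1\cdot\nabla A-E_2\cdot\nabla B .
\]
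By \eqref{AB}, $g|\nabla A|+|\nabla B|\le C\langle Q\rangle(m|\nabla\zeta|+|\nabla\theta|)$. Also $\sigma\le Cg|\log\eps|$.

Let $k(\lambda)$ be a cutoff that equals $1$ for $|\lambda|\le\frac12$ and is supported in $|\lambda|<1$. Where $k\ne1$, we have $q\le C|p-q|\le C\sqrt{\eps D}$. The field $k(1-\chi)V$ is Lipschitz. Set
\[
\mu=\dv\big(k(1-\chi)V\big),\qquad E=Q-k(1-\chi)V .
\]
Then \eqref{prod} holds with
\[
\cE^\eps=C\big(1+D_1+\eps|\nabla\chi|^2+\eps^{-1}q^2\mathbf 1_{\{\chi>0\}}\big),
\]
which is bounded in $L^1$ by Lemmas \ref{angle} and \ref{lift}. For periodic $Q$, take $\chi=0$.
\end{proof}

\section{Compensated Compactness}

The aim of this section is the following result.

\begin{proposition}\label{compact}
Let $(\zeta^\eps,\theta^\eps)$ be measurable maps from a disc $\cB'$ into the interior of $\cS$. Suppose that \eqref{prod} holds for all entropies with $\langle Q\rangle$ bounded, with $\cE^\eps\ge1$ bounded in $L^1$ and $\eps\to0$. Then $q^\eps(\cos\theta^\eps,\sin\theta^\eps)$ has a subsequence that converges a.e.
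\end{proposition}

We again write $u=qe$. For a complex vector $Q$, let $[Q]=\re Q\times\im Q$, so that $[cQ]=|c|^2[Q]$.

\subsection{Entropies with holomorphic generators}
The variable $\omega=\theta-i\zeta$ identifies $\cS$ with the closed upper half-plane. For a constant $L_0$, set
\[
\|G\|_\omega=\sup\big\{\exp(-\tfrac14\im z)\,|G(\omega+z)|:\ |\re z|\le L_0,\ \im z\ge-L_0\big\}.
\]
Let $\cG$ consist of the functions that are holomorphic near $\{\im\omega\ge-L_0\}$ and satisfy $\|G\|_\omega<\infty$ for all $\omega\in\cS$. This class is closed under differentiation.

\begin{lemma}\label{generator}
If $L_0$ is large, there is a linear map $G\mapsto Q^G$ from $\cG$ to entropies such that
\[
|Q^G|/q+g|A^G|+|B^G|\le C\|G\|_\omega .
\]
The map $G\mapsto(A^G,B^G)$ commutes with translations and derivatives in $\theta$. In particular, $\langle Q^G\rangle\le C(\|G\|_\omega+\|G'\|_\omega)$. Moreover, $Q^1=i\hr u+u^\perp$, and
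\[
(A^G,B^G)=(iG,G)+o(1)\|G\|_\omega\qquad\text{as }\zeta\to-\infty .
\]
\end{lemma}

\begin{proof}
We regard \eqref{AB} as a perturbation of the system that reads $A_\zeta=B_\theta$, $B_\zeta=-A_\theta$ for $\zeta\le-1$, and $A_\zeta=B_\zeta=0$ for $\zeta>-1$. Over an interval of length $t$ in the first region, the unperturbed flow replaces $\theta$ by $\theta\mp it$ in $B\mp iA$.

For $\zeta\le-1$, the perturbation is $\partial_\theta$ times a matrix of size $k(\zeta)=Cq^2$. For $\zeta>-1$, use the norm $g|A|+|B|$. The perturbation then has size $k(\zeta)=Cm$, and the unperturbed flow is a contraction because $g$ decreases.

Form the Duhamel series that starts from $(i,1)G(\theta-i\min\{\zeta,-1\})$. Its $j$-th term is bounded by
\[
C\int_{\zeta_j<\dots<\zeta_1<\zeta}\ \prod_{l=1}^jk(\zeta_l)\sup_{0\le t\le1+2|\zeta_j|}|G^{(j)}(\omega+it)|\,d\zeta_1\cdots d\zeta_j .
\]
By Cauchy's estimate on circles of radius $L_0$, this is at most
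\[
C(L_0)\,\|G\|_\omega\Big(\frac1{L_0}\int_{-\infty}^\zeta k(s)\exp(|s|/2)\,ds\Big)^j .
\]
The integral is finite up to $\zeta=0$. Hence the series and its $\theta$-derivatives converge for large $L_0$, and the sum solves \eqref{AB}. Finally, set
\[
Q^G=\int_{-\infty}^\zeta q\big((1-M^2)\hr A^Ge+B^Ge^\perp\big)\,d\zeta .
\]
Use $|1-M^2|\hr\le mg$ and $\|G\|_{\omega+it}\le\exp(t/4)\|G\|_\omega$ for $t\ge0$. These give the bound on $Q^G$ and its continuity up to $\zeta=0$. By \eqref{AB}, $Q^G_\theta=\hr A^Gu^\perp-B^Gu$, so $Q^G$ is an entropy.
\end{proof}

For $\im\kappa>-\frac14$, let $Q_\kappa$ be the entropy generated by $\exp(\kappa\omega)$. Its multipliers have the form $\exp(\kappa\theta)(A,B)(\zeta)$, where
\begin{equation}\label{ode}
A'=\kappa B/\hr,\qquad B'=\kappa(M^2-1)\hr A .
\end{equation}
For $\kappa\ne i$, the formula for $Q_\theta$ gives
\begin{equation}\label{XY}
Q_\kappa=\exp(\kappa\theta)(\hr Xu+Yu^\perp),\qquad
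\hr X=\frac{\hr A-\kappa B}{1+\kappa^2},\quad Y=\frac{B+\kappa\hr A}{1+\kappa^2}.
\end{equation}
With $\cK=(1-M^2)/\hr^2$, we obtain from \eqref{ode} and \eqref{calc}
\begin{equation}\label{chap}
X'=\kappa\hr\cK Y,\qquad Y'=-\kappa\hr X,\qquad \cK'=-(\gamma+1)M^4/\hr^2<0 .
\end{equation}

\begin{lemma}\label{elliptic}
For every $k_0\ge0$ there are $n\in(0,1)$ and $\eta,c,C_1>0$ with the following property. Let $G=\exp(H)$, where $H$ is holomorphic near $\{\im\omega\ge-L_0\}$ and satisfies there
\[
|\re H'|\le k_0,\qquad |\im H'|\le\eta,\qquad |H''|\le\eta .
\]
Put $\hat G=\exp(in\omega)G$. Then, on $\cS$,
\[
|Q^G|+|Q^{\hat G}|\le Cq|G|,\qquad [Q^{\hat G}]-C_1[Q^G]\ge cq^2|G|^2 .
\]
\end{lemma}

\begin{proof}
For real $\kappa=k$, the Wronskian $\im(\bar AB)$ is constant. Letting $\zeta\to-\infty$ shows that it equals $-1$. Hence
\[
[Q_k]=-\frac{\hr q^2\exp(2k\theta)}{1+k^2}.
\]
As $\zeta\to0$ we have $\hr A\to0$, so
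\[
[Q_{k+in}]=n\exp(2k\theta)|Y(0)|^2\qquad\text{on }\{\zeta=0\}.
\]
The value $B(0)$ is holomorphic in $\kappa$ and equals $1$ at $\kappa=0$. We can therefore choose $n\in(0,1)$ so that $B(0)\ne0$ for $\kappa=k+in$, $|k|\le k_0$. The function $q^{-2}\exp(-2k\theta)[Q_{k+in}]$ is then bounded, continuous in $(\zeta,k)$, and positive near $\zeta=0$. Taking $C_1$ large proves the lemma for $G=\exp(k\omega)$, uniformly in $|k|\le k_0$.

In general, fix $\omega_0$ and let $k=\re H'(\omega_0)$. Then
\[
|H(\omega_0+z)-H(\omega_0)-kz|\le\eta(|z|+|z|^2).
\]
On the half-strip in the definition of the norm, we also have $|G(\omega_0+z)|\le C\exp(\eta|\im z|)|G(\omega_0)|$. It follows that
\[
\big\|G-G(\omega_0)\exp(k(\cdot-\omega_0))\big\|_{\omega_0}=o(1)|G(\omega_0)|
\]
uniformly as $\eta\to0$. The same holds after multiplication by $\exp(in\omega)$. Lemma \ref{generator} now gives the result.
\end{proof}

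Let $W(\zeta)=\int_{\zeta_*}^\zeta\sqrt{(M^2-1)_+}\,d\zeta$. It vanishes for subsonic states, and $W(0)<\infty$.

\begin{lemma}\label{lax}
Fix $\zeta_1\in[\zeta_*,0)$ and put $W_1=W(\zeta_1)$. For real $k$ with $|k|\ge1$, there are real linear combinations $P_k,\tilde P_k$ of the real and imaginary parts of $Q_k$ and $\partial_kQ_k$ such that:
\begin{enumerate}
\item[(i)] $P_k\times\tilde P_k\ge0$ on $\cS$;
\item[(ii)] for each $\eta>0$,
\[
|P_k|+|\tilde P_k|\le C_\eta\,q(1+|\omega|)\exp\big(k\theta+|k|(|W-W_1|+\eta)\big);
\]
\item[(iii)] at every $\zeta\le0$ if $\zeta_1=\zeta_*$, and at every $\zeta<\zeta_1$ otherwise,
\[
\liminf_{|k|\to\infty}|k|^{-1}\log\big(\exp(-2k\theta)P_k\times\tilde P_k\big)\ge2|W-W_1| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
1. Since the Wronskian above is nonzero, $\re Q_k$ and $\im Q_k$ account for all real solutions of \eqref{chap}. Let $P_k$ and $P_k^\flat$ correspond to the data
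\[
(X,Y)(\zeta_1)=\big(\sgn k\,\sqrt{-\cK(\zeta_1)},\,1\big)
\qquad\text{and}\qquad (X,Y)(\zeta_1)=(-1,0).
\]
Put $\tilde P_k=\partial_kP_k+P_k^\flat$. With $(X,Y)$ the first of these solutions,
\[
P_k\times\tilde P_k=\exp(2k\theta)\,\hr q^2(1+Z),\qquad Z=X\partial_kY-Y\partial_kX .
\]
From \eqref{chap},
\[
Z'=-\hr(X^2+\cK Y^2),\qquad (X^2+\cK Y^2)'=\cK'Y^2 .
\]
Both $Z$ and $X^2+\cK Y^2$ vanish at $\zeta_1$. If $v$ is a primitive of $\hr$, then
\begin{equation}\label{Z}
Z(\zeta)=\int_{\zeta_1}^\zeta\big(v(\zeta)-v(t)\big)|\cK'(t)|Y(t)^2\,dt\ge0
\end{equation}
on both sides of $\zeta_1$. This proves (i).

2. In the supersonic region, $Y_{vv}=k^2|\cK|Y$. Move from $\zeta_1$ toward $0$ if $\zeta_1=\zeta_*$, and toward $\zeta_*$ otherwise. Along the way, $Y$ is positive and increasing. Over a $v$-interval of length $l$, it is multiplied by at least $\cosh(|k|\,l\min\sqrt{|\cK|})$. Fine partitions give
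\[
\liminf|k|^{-1}\log Y\ge|W-W_1|
\]
on this range. With \eqref{Z}, this proves (iii) for $\zeta<0$.

Now let $\zeta_1=\zeta_*$ and let $\zeta$ be near $0$. There $\hr$ and $M^2$ are comparable to $|\zeta|^{N/2}$ and $|\zeta|^{-1}$. Restricting \eqref{Z} to $[3\zeta,2\zeta]$ gives $\hr Z\ge cY(3\zeta)^2$. Since $Y$ increases, (iii) holds at $\zeta=0$ as well.

3. For $0<\eta\le1$, put $\varpi^2=|M^2-1|+\eta^2M^2$, so that $\varpi\ge\eta$. For a real solution of \eqref{ode}, let $\cN^2=B^2+\varpi^2\hr^2A^2$. Then
\[
(\cN^2)'=2k(M^2-1+\varpi^2)\hr AB+(\varpi^2\hr^2)'A^2 .
\]
The first term has modulus at most $|k|\big(2\sqrt{(M^2-1)_+}+\eta M\big)\cN^2$, and $\int_{-\infty}^0M\,d\zeta<\infty$. The function $\log(\varpi\hr)$ has bounded variation on $(-\infty,\zeta']$ for each $\zeta'<0$. It decreases near $0$, by \eqref{calc}. Gronwall's inequality therefore gives, for $t$ between $\zeta_1$ and $\zeta$,
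\[
\cN(\zeta)\le C_\eta\exp\big(|k|(|W(\zeta)-W(t)|+C\eta)\big)\cN(t).
\]
The pair $\partial_k(A,B)$ solves \eqref{ode} with a source of norm at most $\varpi\cN$, and $|\int_{\zeta_1}^\zeta\varpi|\le C(1+|\zeta|)$. The data at $\zeta_1$ are $O(|k|)$. Duhamel's formula and \eqref{XY} yield (ii), after renaming $\eta$.
\end{proof}

\subsection{Reduction of the Young measure}
Let $\cG_0$ consist of those $G\in\cG$ for which $G$ and $G'$ are bounded and $G\to0$ at infinity. The corresponding entropies vanish at infinity in $\cS$.

\begin{lemma}\label{reduction}
Let $\nu$ be a nonnegative measure on $\cS$ with $\nu(\cS)\le1$. Suppose that
\begin{equation}\label{tartar}
\int Q\times\tilde Q\,d\nu=\int Q\,d\nu\times\int\tilde Q\,d\nu
\end{equation}
for all $Q,\tilde Q\in\{\re Q^G:G\in\cG_0\}$. Then $\nu$ is zero or a Dirac mass.
\end{lemma}

\begin{proof}
1. Replace $G$ by $G/(1-i\omega/L)$ and let $L\to\infty$. This extends \eqref{tartar} to all $G$ with $G$ and $G'$ bounded.

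Fix $k\in\R$, and take $k_0=2|k|$ in Lemma \ref{elliptic}. For small $\eta'>0$ and large $L$, define
\[
T_L(\omega)=\int_0^\omega(1-iz/L)^{-\eta'}(1-iz/L^2)^{-2}\,dz .
\]
On $\{\im\omega\ge-L_0\}$, the function $T_L$ is bounded, and
\[
|T_L'|\le2,\qquad |T_L''|\le C/L,\qquad |\im T_L'|\le4\eta' .
\]
For the last bound, note that the second factor is $1+o(1)$ when $|z|\le L^{3/2}$, and that the first is $o(1)$ otherwise. Since $T_L$ is imaginary on the imaginary axis, $|\re T_L|\le2|\theta|$.

Choose $\eta'$ so that $G_L=\exp(kT_L)$ satisfies the hypotheses of Lemma \ref{elliptic} for all large $L$. By \eqref{tartar}, the function $\phi_L=q|G_L|$ obeys
\[
\|\phi_L\|_{L^2(\nu)}\le C\|\phi_L\|_{L^1(\nu)}
\le C\exp(2|k|t)+C\nu(\{|\theta|>t\})^{1/2}\|\phi_L\|_{L^2(\nu)},
\]
with $C$ independent of $L$ and $t$. Take $t$ large, absorb the last term, and let $L\to\infty$. We obtain
\[
\int q^2\exp(2k\theta)\,d\nu<\infty\qquad\text{for every }k\in\R .
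\]
Now $|Q^{G_L}|\le Cq\exp(2|k\theta|)$ and $Q^{G_L}\to Q_k$ pointwise. By dominated convergence, \eqref{tartar} extends to the real and imaginary parts of all $Q_k$. Differentiating under the integral extends it to $\partial_kQ_k$. It therefore holds for the entropies of Lemma \ref{lax}.

2. For four such entropies, \eqref{tartar} shows that the numbers $c_{jl}=\int Q^{(j)}\times Q^{(l)}d\nu$ satisfy
\begin{equation}\label{plucker}
c_{12}c_{34}=c_{13}c_{24}-c_{14}c_{23}.
\end{equation}
Let $(\zeta,\theta)$ and $(\zeta',\theta')$ belong to $\operatorname{supp}\nu$, with $\zeta'<0$. As the first pair, take $(P_k,\tilde P_k)$ based at $\zeta_*$. As the second, take $(P_{-k},\tilde P_{-k})$ based at some $\zeta_1>\max\{\zeta',\zeta_*\}$. Parts (i) and (iii) of Lemma \ref{lax}, with Fatou's lemma near the two points, give
\[
\liminf_{k\to+\infty}\frac{\log(c_{12}c_{34})}{2k}\ge\theta+W(\zeta)-\theta'+W_1-W(\zeta').
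\]
In the factors on the right of \eqref{plucker}, the exponentials $\exp(\pm k\theta)$ cancel. By (ii), the same limit is therefore at most
\[
\max_\cS(W+|W-W_1|)=2W(0)-W_1 .
\]
Let $\zeta_1\to0$, and repeat the argument with $k\to-\infty$. We find that
\begin{equation}\label{order}
|\theta-\theta'|+W(\zeta)\le W(\zeta').
\end{equation}

3. Suppose that $\operatorname{supp}\nu$ contains a point with $\zeta'<0$. By \eqref{order}, it contains no vacuum state, and $\theta$ and $W$ are constant on it. Relation \eqref{tartar} for the pair $(\hr u,u^\perp)$ becomes
\[
\int\hr q^2d\nu=\int\hr q\,d\nu\int q\,d\nu .
\]
If $W>0$, the support is one point, and this identity gives $\nu(\cS)=1$. If $W=0$, place the missing mass $1-\nu(\cS)$ at $q=0$. Since $\hr q$ is strictly increasing on $[0,q_*]$, the identity forces $q$ to be constant. In both cases $\nu$ is a Dirac mass.

Finally, suppose that $\nu\ne0$ is supported on $\{\zeta=0\}$. Repeat Step 2 with both pairs based at $\zeta_*$. This gives $|\theta-\theta'|+2W(0)\le2W(0)$, so the support is one point. Since $P_k\times\tilde P_k>0$ there for large $k$, \eqref{tartar} gives $\nu(\cS)=1$.
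\end{proof}

\subsection{Unbounded angles}
The angles $\theta^\eps$ may diverge at different rates on different sets. We control this with the following inequality, which is used again in \S6.

\begin{lemma}\label{bilinear}
Let $V_1,V_2$ be bounded, compactly supported fields on $\R^2$. Suppose that $\dv V_l=\mu_l+\dv E_l$, where $\mu_l$ is a finite measure and $E_l\in L^2$. Then, writing $V=(V_1,V_2)$ and similarly for $\mu$ and $E$,
\[
\Big|\int V_1\times V_2\Big|\le C|\mu|(\R^2)\,\|V\|_{L^1}^{1/2}\|V\|_{L^\infty}^{1/2}+C\|E\|_{L^2}\|V\|_{L^2}.
\]
\end{lemma}

\begin{proof}
By mollification we may assume that the fields are smooth. Let $\phi_l=\Delta^{-1}\operatorname{curl}V_l$. This is the convolution of $V_l$ with a kernel bounded by $C/|\xi|$. Hence
\[
\|\phi_l\|_{L^\infty}^2\le C\|V_l\|_{L^1}\|V_l\|_{L^\infty},\qquad
\|\nabla\phi_l\|_{L^2}\le\|V_l\|_{L^2}.
\]
The Hodge decomposition gives $\int V_1\times V_2=\int(V_1\cdot\nabla\phi_2-V_2\cdot\nabla\phi_1)$. Integrate by parts.
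\end{proof}

\begin{proof}[Proof of Proposition \ref{compact}]
1. We use the lemmas of Murat and Tartar \cite{Murat,Tartar} in the following form. Let two sequences of planar fields converge weak-$*$ in $L^\infty$. Suppose that each divergence is the sum of a sequence bounded in $L^1$ and a sequence tending to zero in $H^{-1}$. Then their cross product converges weakly to the cross product of the limits.

For any integers $j^\eps$, the sequence $(\zeta^\eps,\theta^\eps-2\pi j^\eps)$ also satisfies \eqref{prod}. Along a subsequence it generates a Young measure on the one-point compactification $\cS\cup\{\infty\}$. At almost every point, the restriction of this measure to $\cS$ satisfies \eqref{tartar}. By Lemma \ref{reduction}, the Young measure is a Dirac mass. Thus the subsequence converges in measure in $\cS\cup\{\infty\}$.

2. Fix $L$ so large that $G=(1-i\omega/L)^{-2}$ satisfies the hypotheses of Lemma \ref{elliptic} with $k_0=1$. For $j\in\mathbb Z$, put
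\[
d_j=(1+|\theta^\eps-2\pi j|)^{-2},\qquad I_j=\int_{\cB'}d_j .
\]
Then $\sum_jd_j\le C$. At the state $(\zeta^\eps,\theta^\eps-2\pi j)$, both $\langle Q^G\rangle$ and $\langle Q^{\hat G}\rangle$ are at most $Cd_j$. Also $q^2|G|^2\ge cq^3$ when $|\theta|\le\pi$. For a cutoff $\psi\in C_c^1(\cB')$, Lemmas \ref{elliptic} and \ref{bilinear} give
\[
\int_{\{|\theta^\eps-2\pi j|\le\pi\}}\psi^2(q^\eps)^3\le C_\psi\big(I_j^{1/2}+\sqrt\eps\big)\int_{\cB'}d_j\cE^\eps .
\]
List the integers as $j_1^\eps,j_2^\eps,\dots$ in order of decreasing $I_j$. Then $I_{j_l^\eps}\le C/l$. Summing over $l>l_0$, we get
\begin{equation}\label{tight}
\int_{\{|\theta^\eps-2\pi j_l^\eps|>\pi\ \text{for all }l\le l_0\}}\psi^2(q^\eps)^3
\le C_\psi\big(l_0^{-1/2}+\sqrt\eps\big).
\end{equation}

3. By Step 1 and a diagonal argument, $(\zeta^\eps,\theta^\eps-2\pi j_l^\eps)$ converges in measure for every $l$. Where one of these limits lies in $\cS$, the field $q^\eps(\cos\theta^\eps,\sin\theta^\eps)$ converges in measure. On the remaining set, $q^\eps\mathbf 1_{\{|\theta^\eps-2\pi j_l^\eps|\le\pi\}}\to0$ in measure for every $l$. By \eqref{tight}, $q^\eps\to0$ in measure there.
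\end{proof}

\section{Convergence to Entropy Solutions}

\subsection{The limit $\eps\to0$}
Fix $R$. By Propositions \ref{energy}, \ref{production} and \ref{compact}, there is a sequence $\eps\to0$ along which
\[
a^\eps\to a\ \text{ uniformly},\qquad u^\eps\to u=-\nabla a\ \text{ and }\ q^\eps\to q=|u|\ \text{ a.e.},
\]
and $\cD^\eps$ converges weakly in $\Omega_R$ to a measure $\cD$. By \eqref{Ferr}, $F\to(\tau\hr-1)u$ in $L^2$. The bound on $\int|\tau S|$ shows that $q>0$ a.e. For all Lipschitz $\psi$,
\begin{equation}\label{massR}
\int_{\Omega_R}(\hr u\cdot\nabla\psi+S\psi)=-\int_{\partial\Omega_R}\tilde J\psi,
\qquad\text{where }0\le\tilde J\le J .
\end{equation}

Let $K$ be a rectangle in the flat part of $\Omega_R$. For the viscous solution and almost every $t>\min_Ka$, the set $K\cap\{a<t\}$ is a nonempty union of discs. Its exterior angle at a point of $\partial K\cap\{a=t\}$ is $\angle(\nn,\nabla a)$. The Gauss--Bonnet theorem gives
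\begin{equation}\label{GB}
\int_{K\cap\{a=t\}}\varkappa\ \ge\ 2\pi-\frac\pi2\#\{l:a(v_l)<t\}-\sum_{\partial K\cap\{a=t\}}\angle(\nn,\nabla a).
\end{equation}
Integrate in $t$, insert the result into the integral of \eqref{ident} over $K$, and drop $D$. Then let $\eps\to0$, using Fatou's lemma for $\tau S$. This proves \eqref{entropy} for almost every translate of $K$ in $\{a>1/R\}$.

\subsection{Estimates independent of $R$}
We now work with this limit, and put $\rho=a_+^N\hr$. Let $\beta\in(-\pi,\pi]$ be the angle from the outward radial direction to $\nabla a$. Since $q\le1$ and $a=\bar a$ on the boundary,
\begin{equation}\label{delta}
\delta:=a-\bar a=\int_r^{R+f_R}(1-a_r)\,dr\ge0,\qquad
1-a_r\ge\frac12\Big(y+\frac{a_\alpha^2}{r^2}\Big).
\end{equation}
In particular, $\delta$ is nonincreasing in $r$. Also, $1-a_r=1-q\cos\beta$ is comparable to $y+\beta^2$. Below, $s_0$ denotes a large constant independent of $R$.

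\begin{lemma}\label{mass}
For $s\ge1$,
\begin{equation}\label{mono}
\int_{\{a>s\}}\Big(\frac{s\rho q^2}{a^3}+2\Big(1-\frac sa\Big)\frac{\rho y}{a^2}\Big)d\xi\le\int\rho_R\,d\alpha+\frac CR .
\end{equation}
Consequently, for $s\ge2$,
\begin{equation}\label{ybound}
s\int_{\{a>s\}}\frac ya\,d\xi\le C,\qquad \int_{\{a>s\}}y^{1+h}\,d\xi\le Cs^{-2h}.
\end{equation}
\end{lemma}

\begin{proof}
Taking $\psi=a^{N-1}(1-s/a)$ on $\{a>s\}$, and $\psi=0$ elsewhere, in \eqref{massR} gives \eqref{mono}. Use it with the values $1$ and $s$. It shows that the integral of $\rho=a^Ny^{N/2}$ over $\{s<a\le2s\}$ is at most $Cs^2$. This set has area at most $Cs^2$, since $a\ge\bar a$. As $1+h<N/2$, H\"older's inequality and dyadic summation give \eqref{ybound}.
\end{proof}

Let $c_N=\frac{N-1}{N-2}$. For a function $\chi(\alpha)\ge0$, define
\[
I(\chi,s)=\int_{\{\bar a\le s<a\}}\chi\,d\xi-c_Ns\int_{\{a>s\}}\chi\frac ya\,d\xi,\qquad
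H_R=\tfrac12(f_R')^2-(c_N-\tfrac12)\rho_R^{\gamma-1}.
\]

\begin{lemma}\label{sharp}
If $\max\{s_0,\min a\}\le s\le R$, then
\begin{equation}\label{global}
\int(a-s)_+d\cD+I(1,s)\le C\Big(1-\frac sR\Big)+Cs^{-2h}+\tfrac12(\Theta-2\pi)_+(a(O)-s)_+^2 .
\end{equation}
If also $s>\max_{\{r\le1\}}a$, then for every nonnegative $\chi\in C^1$,
\begin{equation}\label{local}
I(\chi,s)\le\Big(1-\frac sR\Big)\int\chi H_R\,d\alpha+C_\chi\Big(s^{-2h}+\int_{\{a>s\}}|\beta|^3d\xi\Big).
\end{equation}
\end{lemma}

\begin{proof}
1. Take $w(t)=(t-s)_+$ in \eqref{weighted} and let $\eps\to0$. The function $\Theta_\eps(t)$ tends boundedly to $\Theta$ for $t>a(O)$, and to $2\pi$ for $t<a(O)$. Hence
\begin{multline}\label{pre}
\int(a-s)_+d\cD+\int_{\{a>s\}}\big(q^2(1-\tau\hr)+(a-s)\tau S\big)+\frac\Theta2(R-s)^2\\
\le(R-s)\int_{\partial\Omega_R}F_\partial+\tfrac12(\Theta-2\pi)_+(a(O)-s)_+^2 .
\end{multline}
By \eqref{tau}, on $\{a>s\}$,
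\[
q^2(1-\tau\hr)+(a-s)\tau S\ge1-c_N\frac{sy}a-Cy^{1+h}.
\]
Arc length on $\partial\Omega_R$ is $((R+f_R)^2+(f_R')^2)^{1/2}d\alpha$, and $1-q_\partial^2=\rho_R^{\gamma-1}/R^2$. Using \eqref{tau} again,
\[
F_\partial\,d\mathcal H^1=\Big(R+f_R+\frac{H_R}R+O(R^{-1-2h})\Big)d\alpha .
\]
Finally, $\{a>s\}$ is the disjoint union of $\{\bar a>s\}$ and $\{\bar a\le s<a\}$. For each $\alpha$,
\[
\int_{s+f_R}^{R+f_R}r\,dr+\tfrac12(R-s)^2=(R-s)(R+f_R).
\]
The large terms in \eqref{pre} therefore cancel exactly, and \eqref{global} follows from \eqref{ybound}.

2. For the viscous solution, consider the topological disc
\[
K=\Omega_R\cap\{r>1,\ \alpha_1<\alpha<\alpha_2\}.
\]
For $s<t<R$ and small $\eps$, the set $K\cap\{a<t\}$ borders the whole inner arc and stays away from the outer one. The inner arc and its two corners contribute $\pi-(\alpha_2-\alpha_1)$ to the Gauss--Bonnet formula. On each radial side, the values of $\sgn a_r$ at the points where $a=t$ add up to $1$. Thus, for almost every such $t$,
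\[
\int_{K\cap\{a=t\}}\varkappa\ge\alpha_2-\alpha_1-\sum_{\text{sides}\,\cap\{a=t\}}\Big(\angle(\nn,\nabla a)-\frac\pi2\sgn a_r\Big).
\]
Multiply \eqref{ident} by $(a-s)_+$ and integrate over $K$. We obtain the analogue of \eqref{weighted} on $K$, with $\alpha_2-\alpha_1$ in place of $\Theta_\eps$ and with $\cD^\eps$ dropped. Each radial side adds to the right the term
\[
\int(a-s)_+\Big(F\cdot\nn+\angle(\nn,\nabla a)|a_r|-\frac\pi2a_r\Big)dr .
\]

By a partition of unity, we may assume that $\chi$ vanishes somewhere. Sum over the arcs that make up $\{\chi>c\}$, integrate in $c>0$, and let $\eps\to0$. The side terms are then integrated against $|\chi'|\,d\alpha$. In the limit,
\[
F\cdot\nn=(1-\tau\hr)\partial_{\nn}a,\qquad
\angle(\nn,\nabla a)|a_r|-\frac\pi2a_r=-\partial_{\nn}a+O(|\beta|^3).
\]
Their sum is $O(y|\beta|+|\beta|^3)=O(y^{1+h}+|\beta|^3)$. Moreover $(a-s)_+\le r$, because $s\ge a(O)$. The three formulas after \eqref{pre} hold for each $\alpha$, and they give \eqref{local}.
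\end{proof}

\begin{lemma}\label{bounds}
We have $0\le\delta\le C$ and $\int(a-1/R)_+d\cD\le C$. For $s\ge s_0$,
\begin{equation}\label{dyadic}
\int\delta(s,\alpha)\,d\alpha\le\frac Cs,\qquad
\int_{\{s<r<2s\}}(y+\beta^2)\,d\xi\le C,\qquad \cD(\{r>s\})\le\frac Cs,
\end{equation}
where the integrals are restricted to $\Omega_R$. Moreover,
\begin{equation}\label{strip}
\int_{\{\bar a>R-2\sqrt R\}}\beta^2\,d\xi\to0\qquad\text{as }R\to\infty .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{global} and \eqref{ybound}, for $\max\{s_0,\min a\}\le s\le R$,
\begin{equation}\label{area}
|\{\bar a\le s<a\}|\le C_2+\tfrac12(\Theta-2\pi)_+(a(O)-s)_+^2 .
\end{equation}
Choose $L$ with $\frac12\min\{\Theta,2\pi\}L^2>C_2$. Suppose that $a(O)$ is large, and take $s=a(O)-L$. Since $a$ is $1$-Lipschitz, $\{r<L\}\subset\{\bar a\le s<a\}$. This contradicts \eqref{area} unless $s<\min a$. Hence $\min a>a(O)-L$.

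Now take $s=\min a$. Since $q>0$ a.e., we have $a>s$ a.e., and \eqref{area} bounds the area of $\{\bar a\le s\}$. This bounds $s$, and so $a(O)\le C$. By monotonicity in $r$, $\delta\le C$.

Repeating Step 1 of the previous proof with $s=1/R$ now changes the computation only by bounded terms. This bounds $\int(a-1/R)_+d\cD$.

Enlarge $s_0$ so that $s_0>\max_{\{r\le1\}}a$. Since $\delta$ is nonincreasing, $\{\bar a\le s<a\}$ contains, on each ray, the interval of length $\delta(s+f_R,\alpha)$ that ends at $s+f_R$. Therefore
\begin{equation}\label{lower}
\int_{\{\bar a\le s<a\}}\chi\,d\xi\ge(s-C)\int\chi\,\delta(s+f_R,\alpha)\,d\alpha .
\end{equation}
Together with \eqref{global}, \eqref{area} and \eqref{delta}, this gives \eqref{dyadic}.

Finally, take $s=R-2\sqrt R$. The set $\{a>s\}$ has area $O(R^{3/2})$. By H\"older's inequality and \eqref{ybound}, $\int_{\{a>s\}}y\to0$. Hence \eqref{global} gives $|\{\bar a\le s<a\}|\to0$. Now \eqref{lower} and \eqref{delta} yield \eqref{strip}.
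\end{proof}

The bound on $\beta^2$ in \eqref{dyadic} is not summable over dyadic scales. To use \eqref{local}, we need a gain of integrability.

\begin{lemma}\label{cubic}
For $s\ge s_0$, we have $\int_{\{a>s\}}|\beta|^3d\xi\le Cs^{-h/2}+o(1)$ as $R\to\infty$.
\end{lemma}

\begin{proof}
We use the periodic entropy $Q=Q_{2i}$. On the vacuum circle it reduces to the entropies of Jin--Kohn \cite{JK} for the eikonal equation. Div-curl estimates for that equation of the kind below appear in \cite{GL}.

1. For $\kappa=2i$, equations \eqref{chap} give $Y''+M^2Y'=4(1-M^2)Y$. Thus $Y$ is a nonzero multiple of Chaplygin's solution $q^2\,{}_2F_1(b_1,b_2;3;q^2)$, where
\[
b_1+b_2=2-N/2,\qquad b_1b_2=-3N/2 .
\]
One of $b_1,b_2$ is negative and $(3-b_1)(3-b_2)=3$, so both are less than $3$. Gauss's formula gives
\[
{}_2F_1(b_1,b_2;3;1)=\frac{\Gamma(3)\Gamma(1+N/2)}{\Gamma(3-b_1)\Gamma(3-b_2)}\ne0 .
\]
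After multiplying $Q$ by a constant, we therefore have $B=\exp(2i\theta)$ and $Q_\theta=-Be$ on $\{\zeta=0\}$. By \eqref{AB} and \eqref{tau}, $\hr|A|\le Cy$. Hence $Q(\zeta,\theta)=Q(0,\theta)+O(y)$. Proposition \ref{production} and Lemma \ref{angle} give, in each flat chart,
\[
|\dv Q(u)|\le C\big(\cD+a^{-1}y\,d\xi\big)\qquad\text{on }\{a>1\}.
\]

2. Let $\bar u=-\nabla r$. This is a smooth vacuum flow, and $\dv Q(\bar u)=0$. Let $\bar B$ be the value of $B$ at $\bar u$, and set
\[
V=Q(u)-Q(\bar u)-\bar B(u-\bar u)^\perp .
\]
Since $\bar B$ depends only on $\alpha$, we have $|\nabla\bar B\cdot(u-\bar u)^\perp|\le C(1-a_r)/r$. Thus, for large $r$,
\[
|V|\le C(y+\beta^2),\qquad |\dv V|\le C\big(\cD+r^{-1}(y+\beta^2)\,d\xi\big).
\]
Up to a rotation and a factor of modulus one,
\[
V=\int_0^\beta(\exp(2it)-1)(\cos t,\sin t)\,dt+O(y).
\]
The integral has real part $-\frac23(\sin^3\beta,\ 2-3\cos\beta+\cos^3\beta)$ and imaginary part $\frac23(1-\cos^3\beta,\ \sin^3\beta)$. Their cross product is $\frac49(1-\cos\beta)^3$. By Young's inequality,
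\[
[V]\ge c\beta^6-Cy^{3/2}.
\]

3. Cover $\{s<r<2s,\ \bar a<R-2\sqrt R\}$ by a bounded number of flat charts. Use cutoffs $\psi$ supported in $\{s/2<r<4s,\ \bar a<R-\sqrt R\}$, with $|\nabla\psi|\le Cs^{-1/2}$. By \eqref{dyadic}, $\psi V$ is bounded in $L^1\cap L^\infty$, and its divergence has total variation at most $Cs^{-1/2}$. Lemma \ref{bilinear} and \eqref{ybound} give $\int\beta^6\le Cs^{-2h}$ on this set. Hence, on the same set,
\[
\int|\beta|^3\le\Big(\int\beta^2\Big)^{3/4}\Big(\int\beta^6\Big)^{1/4}\le Cs^{-h/2}.
\]
Sum over dyadic values of $s$ and add \eqref{strip}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\emph{Step 1: The limit $R\to\infty$.} Denote the functions obtained above by $a^R$. They are $1$-Lipschitz and satisfy $|a^R-r|\le C$. Along a sequence $R\to\infty$, they converge locally uniformly to a function $a$.

For each $R$, choose $\eps(R)\le1/R$ so small that the viscous solution is within $1/R$ of $a^R$ in $L^\infty\cap W^{1,1}$, and that
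\[
\int_{\{r<R/2\}}(a^R-1/R)_+\,d\cD^{\eps(R)}\le C .
\]
This is possible by Lemma \ref{bounds}. Propositions \ref{production} and \ref{compact} apply to this sequence on every Euclidean disc compactly contained in $\{a>0\}\setminus\{O\}$. After passing to a subsequence, $\nabla a^R\to\nabla a$ a.e.\ on $\{a>0\}$.

Set $\varphi=-a_+^2/2$ and $\rho=a_+^N\hr$. Bernoulli's law holds by definition, and \eqref{entropy} passes to the limit as before. For a compactly supported Lipschitz function $\psi$ and $\eta>0$, use $\psi\,((a^R_+)^{N+1}-\eta)_+$ in \eqref{massR}. Let $R\to\infty$ and then $\eta\to0$. This gives the mass equation in Definition \ref{def}(i). Evenness is preserved in all these limits.

\emph{Step 2: Two inequalities at infinity.} For a function $v(r,\alpha)$, write
\[
v^s(T,\alpha)=v(s/T,\alpha),\qquad 0<T<1 .
\]
Then $\int_0^1v^s\,dT=s\int_s^\infty v\,r^{-2}dr$.

Insert \eqref{lower}, \eqref{delta} and Lemma \ref{cubic} into \eqref{local}. We may replace $a$ by $r$ in the weights, and shift the lower limits of integration by $O(1)$, at a cost $O(s^{-h/2})$. Indeed, $|a-r|\le C$, and by \eqref{ybound} and H\"older's inequality the integral of $y$ over $\{|r-s|\le C\}$ is $O(s^{-h/2})$. The positive terms are only restricted to a smaller set. Now let $R\to\infty$. Use Fatou's lemma for $a_\alpha^2$, and \eqref{ybound} for the tail of the integral of $y$. Since $\rho^{\gamma-1}=a^2y$, we obtain
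\begin{multline}\label{final1}
\limsup_{s\to\infty}\iint\chi\Big(\tfrac12(a_\alpha^s)^2-(c_N-\tfrac12)(\rho^s)^{\gamma-1}\Big)dT\,d\alpha\\
\le\int\chi\Big(\tfrac12(f')^2-(c_N-\tfrac12)\rho_0^{\gamma-1}\Big)d\alpha
\end{multline}
for every nonnegative $\chi\in C^1$.

By Fatou's lemma, \eqref{mono} holds in the limit with right side $\int\rho_0\,d\alpha$. The case $s=1$ shows that $\rho y/a^2$ is integrable on $\{a>2\}$. Since $q^2+y=1$,
\[
s\int_{\{a>s\}}\frac\rho{a^3}\,d\xi\le\int\rho_0\,d\alpha+\int_{\{a>s\}}\frac{\rho y}{a^2}\,d\xi .
\]
The last term tends to zero as $s\to\infty$. Hence
\begin{equation}\label{final2}
\limsup_{s\to\infty}\iint\rho^s\,dT\,d\alpha\le\int\rho_0\,d\alpha .
\end{equation}

\emph{Step 3: The initial data.} By \eqref{dyadic}, $\delta^s\to0$ in $L^1$ and $a_\alpha^s$ is bounded in $L^2$. Thus $a_\alpha^s\rightharpoonup-f'$ in $L^2$. By \eqref{final2}, $(\rho^s)^{\gamma-1}$ is bounded in $L^{N/2}$, and $N/2>1$. Let $v$ be a weak limit along some sequence $s\to\infty$. Weak lower semicontinuity in \eqref{final1} gives
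\[
\int_0^1v\,dT\ge\rho_0^{\gamma-1}\qquad\text{for a.e. }\alpha .
\]
By Jensen's inequality and \eqref{final2},
\[
\iint v^{N/2}\ge\int\rho_0\,d\alpha\ge\limsup\iint\big((\rho^s)^{\gamma-1}\big)^{N/2}\ge\iint v^{N/2}.
\]
Equality holds throughout. So $v=\rho_0^{\gamma-1}$, and the convergence is strong. That is, $\rho^s\to\rho_0$ in $L^1$. Now \eqref{final1} with $\chi=1$ shows that $a_\alpha^s\to-f'$ strongly in $L^2$.

For large $r$, the velocity is $\nabla\Phi=\xi-a\nabla a$. Its angular component is $-aa_\alpha/r$, and its radial component is $f-\delta+a(1-a_r)$. By \eqref{dyadic}, the average of $a(1-a_r)$ over $\{s<r<2s\}$ is $O(1/s)$. Therefore
\[
s^{-2}\int_{\{s<r<2s\}}\big(|\rho-\rho_0|+|\nabla\Phi-\nabla(rf)|\big)\,d\xi\to0 .
\]
By dyadic summation, the same holds on $\{r<s\}$. After the change of variables $x=t\xi$, this is Definition \ref{def}(iii). \qed

\subsection{Proof of Proposition \ref{shock}}
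Choose coordinates so that the line is $\{\xi_1=0\}$ and the flow crosses it from left to right. By \eqref{red}, the two states $u^\pm$ have the same value of $u_2$ and the same flux $j=\hr u_1>0$. Since $\tau S$ is bounded below near the point, blowing up \eqref{entropy} shows that its right side is nonnegative for the two-state flow and $K=[-1,1]^2$.

Replace the jump by a thin, smooth, monotone transition $u_1(\xi_1)$. This changes the right side of \eqref{entropy} by an arbitrarily small amount. The potential is monotone in each coordinate, so its sublevel sets in $K$ are connected, and \eqref{GB} is an equality. The right side of \eqref{entropy} then equals
\[
\int_K\big(\dv((\tau\hr-1)u)+q\dv e\big)=\int_K\tau\dv(\hr u)=-2\int_{u^-}^{u^+}(\hr u_1-j)\,d\tau .
\]
For fixed $u_2$, the function $\hr u_1$ first increases and then decreases in $u_1>0$. It therefore exceeds $j$ between the two states. Hence $\tau$, and with it $q$, is smaller at $u^+$ than at $u^-$. Since $a$ is continuous, the density is larger at $u^+$. \qed

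\section{Shock Reflection and Flows in Sectors}

\begin{proof}[Proof of Theorem \ref{wedge}]
Rotate so that $\Lambda=\{0<\alpha<\alpha_0\}$. Extend the data evenly to the cone with $\Theta=2\alpha_0$; the extension of $f$ is Lipschitz. Theorem \ref{main} gives an even solution. Every compactly supported Lipschitz function on $\overline\Lambda$ has an even Lipschitz extension. Hence
\[
\int_\Lambda(\rho\nabla\varphi\cdot\nabla\psi-2\rho\psi)\,d\xi=0
\]
for all such $\psi$. This is the mass equation together with the wall condition. The other conditions follow by restriction.

For shock reflection, let the wedge be $\{|x_2|<x_1\tan\theta_w\}$. Let the incident shock reach the tip at $t=0$, with the gas at rest ahead of it and moving with velocity $(v_1,0)$ behind it. The upper half of the flow region is the sector $\{\theta_w<\alpha<\pi\}$. There, $\rho_0$ takes two constant values and
\[
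f(\alpha)=v_1\min\{\cos\alpha,0\}.
\]
These data satisfy \eqref{data} for every $\theta_w$ and every shock strength. Reflecting the solution in the $x_1$-axis gives a solution outside the whole wedge. The entropy condition also holds across this axis, because it holds on the cone.
\end{proof}

Constant data in the same sector give a global entropy solution of Prandtl's problem for every ramp angle and every Mach number. Sectors of opening greater than $\pi$ give one for Lighthill's problem of shock diffraction at any convex corner.

\end{document}
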